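\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\cc}{{\mathbb C}}
\newcommand{\qq}{{\mathbb Q}}
\newcommand{\pp}{{\mathbb P}}
\newcommand{\Ee}{{\mathscr E}}
\newcommand{\Tt}{{\mathscr T}}
\newcommand{\Aa}{{\mathscr A}}
\newcommand{\PP}{{\mathsf P}}
\newcommand{\QQ}{{\mathsf Q}}
\newcommand{\MB}{M_{\rm B}}
\newcommand{\irr}{{\rm irr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\MC}{MC}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\LS}{LS}
\DeclareMathOperator{\QCoh}{QCoh}
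\DeclareMathOperator{\DMod}{DMod}

\title{Inverting Direct Images\\ in Non Abelian Hodge Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that higher direct images of local systems on a compact curve can be undone. Let $\sigma$ be an $SL_n$-local system on a curve of genus $g$, with $g,n\geq 2$ and $(g,n)\neq(2,2)$. Take a tensor product of pullbacks of $\sigma$ to any variety, push it forward by any morphism, and choose an irreducible constituent for general $\sigma$. We prove that this defines a morphism of character varieties which is either constant or finite. In the second case, another direct image recovers every semisimple $\sigma$ from its image. The proof combines a Plancherel formula for the Hitchin metric with the spectral action of the geometric Langlands program.
\end{abstract}

\tableofcontents

\section{Introduction}

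The Non Abelian Hodge Correspondence matches semisimple local systems on a smooth projective variety with polystable Higgs bundles whose Chern classes vanish. It is compatible with higher direct images \cite{SimpsonFam,Sabbah}, and for semistable families of curves Donagi, Pantev and Simpson \cite{DPS} found an algebraic formula for the direct image on the Higgs side. One wants such formulas because direct images are the main source of new local systems. They give the families of \cite{SimpsonFam}, and they underlie the construction and verification of Hecke eigensheaves \cite{FGV,DPS2}.

In its general form the construction starts from a local system $\sigma$ on a smooth projective curve $C$, and morphisms $p_1,\ldots,p_k:Y\to C$ and $f:Y\to U$. It produces
\begin{equation}\label{intro}
T(\sigma)=\bigoplus_i R^if_!\,(p_1^*\sigma\otimes\cdots\otimes p_k^*\sigma),
\end{equation}
which is a local system after shrinking $U$. One then keeps a single irreducible constituent $\Phi(\sigma)$. The goal of this paper is to determine how much of $\sigma$ survives. For $SL_n$-local systems the answer is all or nothing:
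\[
\boxed{\ \begin{minipage}{4.4in}
\centering
Either $\Phi(\sigma)$ is independent of $\sigma$,\\
or $\sigma$ is recovered from $\Phi(\sigma)$ by a construction of the form \eqref{intro}.
\end{minipage}\ }
\]

Several special direct images are known to be invertible. Examples are the Radon transform \cite{Brylinski}, Katz's middle convolution \cite{Katz}, and the passage from $\sigma$ to its Hecke eigensheaf \cite{FGV}. The induced maps of moduli spaces have been studied for finite coverings \cite{BHJL} and for the Nahm transform, which Szab\'o \cite{Szabo} showed to be an isometry. Each of these results uses the particular shape of the kernel, and we know of no earlier one that applies to arbitrary $Y$, $f$ and $p_j$. In general there is no evident candidate for an inverse. The expression \eqref{intro} is not linear in $\sigma$, and most of it has been discarded. Moreover the dichotomy is false in rank one, where a direct image can factor through a quotient torus of the character variety.

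Our main result is Theorem \ref{mainth}. We first show that the constituents of $T(\sigma)$ for general $\sigma$ are single valued, and extend to morphisms $\Phi$ on the whole character variety. We call these morphisms \emph{transforms}. The theorem says that a nonconstant transform is a finite morphism, and that it has an inverse valid at every point, reducible points included. Several inputs on different curves are allowed, and then each input on which $\Phi$ depends is recovered separately. It follows that $\sigma$ is of geometric origin, or integral, as soon as any one nonconstant transform of it is. It also follows that an irreducible local system obtained from a very general $\sigma$, on a variety of any dimension, is either of geometric origin or gives $\sigma$ back.

The proof has two halves. The first is Hodge theoretic. The graph of an unramified transform is a component of a cohomology jump locus. Such loci are hyperk\"ahler, by an argument of Simpson \cite{SimpsonSub} and Arapura \cite{Arapura}. On the other hand, the Goldman form is logarithmic, and this forces it to pull back to a multiple of itself. Together these facts give a Plancherel formula for the energy of harmonic bundles, which implies properness. Ramified transforms are reduced to unramified ones by repeated middle convolution.

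The second half turns finiteness into an inverse. Finiteness makes $\sigma$ an isolated point of a jump locus with coefficients in $\Phi(\sigma)$. A Schur functor converts this locus into the support of a perfect complex, and we let that complex act on $D$-modules on the stack of bundles. The idea of using the spectral action to split off the contribution of an isolated point from a delta sheaf is due to F\ae rgeman \cite{Faergeman}, who applied it to rigid local systems. Our local systems are far from rigid, and the Schur functor supplies the missing isolated point. Its use is modelled on the convolution formalism for abelian varieties \cite{KW}.

The paper is arranged as follows. Section \ref{prelim} fixes the language and recalls the facts we need from non abelian Hodge theory. Section \ref{setup} constructs the transforms and states the results. Section \ref{sec-pl} proves the Plancherel formula, and Section \ref{sec-fin} deduces finiteness. Section \ref{sec-inv} constructs the inverse. Section \ref{further} proves the corollaries and discusses the hypotheses.

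\section{Preliminaries}\label{prelim}

We introduce the diagrams which encode direct images, and then collect what is needed about harmonic bundles and their moduli.

\subsection{The underlying diagrams}

Varieties are reduced and quasi-projective over $\cc$. Local systems have finite rank over $\cc$, and a \emph{constituent} is an irreducible subquotient. We put $b(X,L)=\sum_i\dim H^i(X,L)$.

For $U$ smooth and connected, $\MB(U,N)$ denotes the affine character variety. Its points are the semisimple local systems of rank $N$, and finitely many trace functions embed it as a closed subvariety of an affine space. A subset is \emph{bounded} if every trace function is bounded on it.

\begin{definition}
Let $X_1,\ldots,X_r$ and $U$ be smooth connected varieties. A \emph{diagram} $D$ from $(X_a)$ to $U$ is a morphism of varieties $f:Y\to U$ together with, on each connected component of $Y$, a finite and possibly empty list of morphisms $p_j$ to varieties $X_{a(j)}$. For a tuple $L=(L_a)$ of local systems on the $X_a$, put
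\[
E(L)=\bigotimes_j p_j^*L_{a(j)},\qquad T_D(L)=\bigoplus_i R^if_!E(L).
\]
\end{definition}

Over a dense open subset of $U$ the map $f$ is a topological fiber bundle \cite{Verdier}, and there $T_D(L)$ is a local system for all $L$. We always restrict $T_D(L)$ to such a subset, and we shrink it freely. This does not affect constituents, because $\pi_1(U')\to\pi_1(U)$ is surjective for $U'\subset U$ dense open. For the same reason $\MB(U,N)$ is closed in $\MB(U',N)$.

\begin{definition}
A local system $V$ on $U$ is \emph{obtained from} $L$ if there is a diagram $D$ such that every constituent of $V$ is a constituent of $T_D(L)$. It is \emph{of geometric origin} if it is obtained from the empty tuple.
\end{definition}

A diagram $f:Y\to B$ is \emph{projective} if $Y$ and $B$ are smooth and projective and every component of $Y$ dominates $B$. We then write $U\subset B$ for a dense open subset over which $f$ is smooth, and $Y_u$ for the fiber over a point $u\in U$. We ignore the trivial case where $B$ is a point.

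By the Lefschetz theorem \cite{GM} there is a smooth affine curve $U_1\subset U$ with $\pi_1(U_1)\to\pi_1(U)$ surjective. Compactifying $f^{-1}(U_1)\to U_1$ gives a projective diagram over a curve which computes $T_D(L)|_{U_1}$. This will allow us to assume that $B$ is a curve and $U$ is affine.

\subsection{Harmonic bundles and direct images}

\begin{theorem}\label{nah}
Let $X$ be a smooth projective variety.
\begin{enumerate}
\item {\rm (\cite{SimpsonHBLS})} The correspondence between semisimple local systems and polystable Higgs bundles with vanishing Chern classes is compatible with pullbacks, tensor products and duals. The cohomology of a semisimple local system on $X$ is isomorphic to the hypercohomology of the Dolbeault complex of its Higgs bundle.
\item {\rm (\cite{Sabbah})} If $h:X\to B$ is a morphism to a smooth projective variety and $L$ is semisimple, then $Rh_*L$ is a direct sum of shifts of simple perverse sheaves.
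\end{enumerate}
\end{theorem}

In particular, let $D$ be a projective diagram whose inputs are projective curves. Then $T_D(\sigma)$ is semisimple for every tuple $\sigma$ of semisimple local systems.

\begin{lemma}\label{compose}
Let $(C_a)$ be a possibly empty tuple of smooth projective curves, and let $B$ be a smooth projective compactification of $U$.
\begin{enumerate}
\item For every diagram $D$ from $(C_a)$ to $U$ there is a projective diagram $D'$ to $B$ such that, for all $\sigma$, the constituents of $T_D(\sigma)$ occur in $T_{D'}(\sigma)$.
\item Let $D$ be a projective diagram from $(C_a)$ to $B$, and let $D_1$ be a diagram from $U$ to $U_1$. There is a projective diagram $D_2$ with the following property. If $\sigma$ is semisimple and $V$ is a semisimple local system on $U$ whose constituents occur in $T_D(\sigma)$, then the constituents of $T_{D_1}(V)$ occur in $T_{D_2}(\sigma)$.
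\end{enumerate}
In part 2 the morphism of $D$ need not be smooth over $U$.
\end{lemma}

\begin{proof}
For part 1, choose a smooth dense open $Y_0\subset Y$ and a smooth projective compactification $\overline Y$ of $Y_0$ on which the maps to $B$ and to the curves are defined. By the long exact sequences for $R^if_!$, a constituent coming from $Y$ comes from $\overline Y$, from $\overline Y-Y_0$ or from $Y-Y_0$. The last two have smaller dimension, so we conclude by induction. Components which do not dominate $B$ can be discarded.

For part 2, Theorem \ref{nah} shows that each irreducible summand of $V$ is, up to shift, a direct summand of $Rf_*E(\sigma)|_U$. Substitute this complex for each copy of $V$ in $T_{D_1}(V)$. By base change and the K\"unneth formula, the result is computed by a diagram whose total space is a fiber product. That diagram depends only on $D$ and $D_1$. Now apply part 1.
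\end{proof}

Thus nothing is lost by using projective diagrams, and nothing is gained by iterating them. Part 1 also shows that for semisimple local systems our definition of geometric origin is the usual one.

The next lemma reads multiplicities off the Betti numbers of a projective variety, where Theorem \ref{nah} applies.

\begin{lemma}\label{betti}
Let $h:X\to B$ be a morphism from a smooth projective variety to a smooth projective curve, dominant on each component and smooth over $U\ni u$. For $s\in B-U$ let $\phi_s$ be the vanishing cycle complex of the constant sheaf along $X_s$. Let $L$ be semisimple on $X$, and put $H=\bigoplus_iR^ih_*L|_U$.
\begin{enumerate}
\item The eigenvalues of the local monodromies of $H$ lie in a finite set of roots of unity which is independent of $L$.
\item If $\tau$ is an irreducible local system on $B$ and $[H:\tau]$ is its multiplicity in $H$, then
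\begin{gather*}
b(X,L\otimes h^*\tau^{\vee})=\rk(\tau)\,\beta(L)+4\,[H:\tau],\\
\text{where}\quad \beta(L)=-\chi(B)\,b(X_u,L)+\sum_s b(X_s,\phi_s\otimes L).
\end{gather*}
\end{enumerate}
\end{lemma}

\begin{proof}
Since $L$ is a local system on all of $X$, its nearby and vanishing cycles are those of the constant sheaf tensored with $L|_{X_s}$. The monodromy acts on the first factor, so part 1 follows from the monodromy theorem.

Write $Rh_*L=\bigoplus P_i[-i]$ with $P_i$ semisimple perverse. For such a $P$, of generic rank $\rho$,
\[
\chi(B,P\otimes\tau^\vee)=\rk(\tau)\Big(-\chi(B)\rho+\sum_s\dim\phi_s(P)\Big).
\]
The cohomology lies in degrees $-1,0,1$, and in degrees $\pm1$ its dimension is the multiplicity of $\tau[1]$ in $P$. So its total dimension is the Euler characteristic plus four times that multiplicity. Sum over $i$, using that vanishing cycles commute with $Rh_*$.
\end{proof}

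\subsection{The moduli spaces}\label{moduli}

\begin{hypothesis}\label{hyp}
From now on $C_1,\ldots,C_r$ are smooth projective curves of genera $g_a\geq2$, and $n_1,\ldots,n_r$ are integers with $n_a\geq2$ and $(g_a,n_a)\neq(2,2)$.
\end{hypothesis}

Let $R=\prod_a\Hom(\pi_1(C_a),SL_{n_a})$, and let $M=\prod_aM_a$ be the product of the corresponding character varieties. A point of $M$ is a tuple $\sigma=(\sigma_a)$ of semisimple local systems with trivial determinants. Let $M^{\irr}$ be the smooth open subset where every $\sigma_a$ is irreducible.

\begin{proposition}\label{topology}
The variety $R$ is irreducible, $M$ is normal, and $M-M^{\irr}$ has codimension at least $2$. Any Zariski open $M^\circ\subset M^{\irr}$ whose complement has codimension at least $2$ is simply connected, and $b_2(M^\circ)\leq r$.
\end{proposition}

\begin{proof}
For the first sentence see \cite[\S11]{SimpsonMod} and \cite{RBC}. The manifold $M_a^{\irr}$ is homeomorphic to the moduli space of stable $SL_{n_a}$-Higgs bundles. Under Hypothesis \ref{hyp} the latter contains the cotangent bundle of the moduli space of stable $SL_{n_a}$-bundles, with complement of codimension at least $2$ \cite[Theorem II.6]{Faltings}. That moduli space is simply connected and its $\pi_2$ has rank one \cite{DU}. Finally, removing a subvariety of codimension at least $2$ from a smooth variety changes neither $\pi_1$ nor $\pi_2$.
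\end{proof}

Consider either $M_a^{\irr}$, or $\MB(B,N)^{\irr}$ for a projective curve $B$ of genus at least $2$. We use the following facts about these spaces \cite{Hitchin,Fujiki,SimpsonMod}.
\begin{enumerate}
\item[(H1)] There is a hyperk\"ahler structure $(\mathbf g,I,J,K)$, where $I$ comes from the moduli space of Higgs bundles and $J$ from the character variety. The form $\Omega=\omega_K+\sqrt{-1}\,\omega_I$ is a nonzero constant multiple of the Goldman form \cite{Goldman}.
\item[(H2)] The circle acts by rotating the Higgs field $\varphi$. Its suitably normalized generator $\xi$ satisfies $\iota_\xi\omega_I=d\mu$, where $\mu=\|\varphi\|^2_{L^2}$ is the energy.
\item[(H3)] A subset is bounded in the character variety if and only if $\mu$ is bounded on it.
\end{enumerate}
In (H3), one direction holds because the harmonic metric minimizes energy. The other holds because $\mu$ bounds the Hitchin map, which is proper.

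\begin{lemma}[cf.\ \cite{Arapura}]\label{jump}
Let $\mathcal M$ be a finite product of such spaces, and let $X$ be smooth projective. For $x\in\mathcal M$ let $L(x)$ be, on each component of $X$, a fixed tensor product of pullbacks of the members of $x$ and their duals. Then
\[
\Sigma=\{x\in\mathcal M:\ b(X,L(x))\geq m\}
\]
is Zariski closed and invariant under the circle. Its tangent space at any smooth point is stable under $I$. In particular its components have even codimension.
\end{lemma}

\begin{proof}
By semicontinuity $\Sigma$ is Zariski closed. By Theorem \ref{nah} it is also a jump locus for Dolbeault cohomology. Hence it is analytic for $I$, and invariant under scaling the Higgs field. Its regular points for $I$ are dense in it, so by continuity the tangent spaces of its smooth locus are stable under $I$. They are stable under $J$ as well, so they are quaternionic subspaces.
\end{proof}

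\section{Main setup and results}\label{setup}

In Section \ref{sec-tr} we show that the constituents of a direct image define morphisms of character varieties. These are the subject of the Main Theorem, stated in Section \ref{sec-main}.

\subsection{The transforms}\label{sec-tr}

\begin{proposition}\label{transforms}
Let $D$ be a projective diagram from $(C_a)$. There are morphisms $\Phi_j:M\to\MB(U,N_j)$, integers $m_j>0$, and a Zariski open $M^\circ\subset M^{\irr}$ defined over $\qq$, whose complement has codimension at least $2$, such that:
\begin{enumerate}
\item for $\sigma\in M^\circ$ the $\Phi_j(\sigma)$ are irreducible and pairwise distinct, and $T_D(\sigma)\cong\bigoplus_j\Phi_j(\sigma)^{\oplus m_j}$;
\item for every $\sigma\in M$ the local system $\bigoplus_j\Phi_j(\sigma)^{\oplus m_j}$ is a direct summand of $T_D(\sigma)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $T=T_D$. We first find an $M^\circ$ on which $\rk T(\sigma)$ and $\dim\End T(\sigma)$ are constant. For this we may assume that $B$ is a curve. Let $X$ be a smooth projective compactification of $f^{-1}(U)\times_Uf^{-1}(U)$ mapping to $Y\times_BY$, and let $L(\sigma)$ be the pullback of $E(\sigma)\boxtimes E(\sigma)^\vee$. By the K\"unneth formula and Poincar\'e duality, its total direct image on $U$ is $T(\sigma)\otimes T(\sigma)^\vee$.

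Let $M^\circ\subset M^{\irr}$ be the set where both $b(Y_u,E(\sigma))$ and $b(X,L(\sigma))$ are minimal. It is open and defined over $\qq$, and its complement has codimension at least $2$ by Lemma \ref{jump}. The rank of $T(\sigma)$ is constant on it. By Lemma \ref{betti} with $\tau$ trivial, so is
\[
\sum_sb(X_s,\phi_s\otimes L(\sigma))+4\dim\End T(\sigma).
\]
Each term is upper semicontinuous, so each is constant.

Let $R^\circ\subset R$ be the preimage of $M^\circ$. The Betti numbers of $Y_u$ are constant over $R^\circ$, so the $T(\rho)_u$ form an algebraic vector bundle $\Tt$ on $R^\circ$ with an action of $\pi_1(U)$. Its commutant is a subbundle of $\End\Tt$, since it has constant fiber dimension, and its fibers are semisimple algebras. The commutant is therefore a separable algebra, and its center defines a finite \'etale cover of $R^\circ$.

The points of this cover over $\rho$ are the isomorphism classes of constituents of $T(\rho)$. So the cover is trivial along the fibers of $R^\circ\to M^\circ$, and comes from a covering of $M^\circ$. By Proposition \ref{topology} it is trivial. Thus $\Tt$ is a direct sum of isotypic subbundles, with constant multiplicities $m_j$. Their characters divided by $m_j$ are invariant regular functions on $R^\circ$. They descend to $M^\circ$ and extend to $M$ by normality. This defines the $\Phi_j$ and proves part 1.

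For part 2, represent $\sigma$ by a semisimple $\rho_0\in R$. Choose a germ of smooth curve mapping to $R$, with closed point going to $\rho_0$ and generic point into $R^\circ$. Let $O$ be its local ring and $t$ a uniformizer. The total direct image with coefficients in $O$ is a local system $H$ of finitely generated $O$-modules, and $H/tH\subset T(\sigma)$. The reduction of $H/\text{torsion}$ is a quotient of $H/tH$, and it has the character of $\bigoplus\Phi_j(\sigma)^{\oplus m_j}$. Since $T(\sigma)$ is semisimple, the claim follows.
\end{proof}

\begin{definition}
A \emph{transform} is one of the morphisms $\Phi_j:M\to\MB(U,N_j)$ attached to a projective diagram. It is \emph{unramified} if $B$ is a curve of genus at least $2$ and its values lie in $\MB(B,N_j)$.
\end{definition}

\subsection{The Main Theorem}\label{sec-main}

\begin{theorem}\label{mainth}
Assume Hypothesis \ref{hyp}. Let $\Phi:M\to\MB(U,N)$ be a transform, and let $A\subset\{1,\ldots,r\}$ be the set of indices $a$ such that $\Phi$ depends on $\sigma_a$.
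\begin{enumerate}
\item The induced morphism $\prod_{a\in A}M_a\to\MB(U,N)$ is finite.
\item For each $a\in A$ there is a diagram $D_a$ from $U$ to $C_a$ such that, for every $\sigma\in M$, every irreducible summand of $\sigma_a$ is a constituent of $T_{D_a}(\Phi(\sigma))$.
\item If $\Phi$ is unramified, then on a dense Zariski open subset of $M$ it commutes with $I,J,K$ and satisfies
\[
\Phi^*\mathbf g=\sum_{a\in A}c_a\,\mathbf g_a,\qquad \mu(\Phi(\sigma))=c_0+\sum_{a\in A}c_a\,\mu(\sigma_a),
\]
for real constants $c_0$ and $c_a>0$.
\end{enumerate}
\end{theorem}

Call a semisimple local system \emph{integral} if its traces are algebraic integers.

\begin{corollary}\label{reflect}
For every $\sigma\in M$, the local system $\Phi(\sigma)$ is of geometric origin if and only if $\sigma_a$ is of geometric origin for all $a\in A$. The same holds for integrality.
\end{corollary}

Call $\sigma\in M$ \emph{very general} if it lies on no proper closed subvariety defined over $\qq$.

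\begin{corollary}\label{minimal}
Let $\sigma\in M$ be very general, and let $V$ be an irreducible local system, on any smooth connected variety, which is obtained from $\sigma$. There is a unique subset $A$ such that $V$ is obtained from $(\sigma_a)_{a\in A}$ and each $\sigma_a$ with $a\in A$ is obtained from $V$. In particular, if $r=1$, either $V$ is of geometric origin or $\sigma$ is obtained from $V$.
\end{corollary}

We prove the three parts of the theorem in the order 3, 1, 2.

\section{The Plancherel formula}\label{sec-pl}

Here we prove part 3 of Theorem \ref{mainth}. We first determine $\Phi^*\Omega$ using only the Betti structure, and then use Higgs bundles to pass from $\Omega$ to the metric.

\subsection{The Goldman form is logarithmic}

The following lemma expresses the relation between the Goldman form and $K_2$; compare \cite{FG}.

\begin{lemma}\label{log}
Let $S$ be a smooth connected variety. Let $\eta$ be a linear combination of pullbacks of Goldman forms under morphisms from $S$ to spaces $\MB(B,N)^{\irr}$, for various projective curves $B$ and ranks $N$. If $\eta$ is exact, then $\eta=0$.
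\end{lemma}

\begin{proof}
Over a finite extension $\Lambda$ of $\cc(S)$, each of the morphisms is given by a representation $\rho:\pi_1(B)\to GL_N(\Lambda)$. The Goldman form is the cup square, for the trace pairing, of the cocycle $\gamma\mapsto d\rho(\gamma)\rho(\gamma)^{-1}$. So its pullback is the value on $\rho_*[B]$ of the $2$-cocycle
\[
c(x,y)=\tr\,(x^{-1}dx\wedge dy\,y^{-1})\in\Omega^2_{\Lambda/\cc}
\]
of the stable group $GL(\Lambda)$.

Since $SL(\Lambda)$ is perfect, there is an exact sequence
\[
K_2(\Lambda)\to H_2(GL(\Lambda),\mathbb Z)\to H_2(\Lambda^\times,\mathbb Z)\to0 .
\]
The group $K_2(\Lambda)$ is generated by Steinberg symbols, which come from pairs of diagonal matrices \cite{Milnor}. Hence $H_2(GL(\Lambda),\mathbb Z)$ is generated by cycles of diagonal matrices. On these, $c$ takes values which are sums of forms $d\log v\wedge d\log w$.

Thus on some smooth variety $S'$, generically finite and dominant over $S$, the form $\eta$ is a linear combination of $d\log v\wedge d\log w$ with $v,w$ units. It then has logarithmic poles on a normal crossings compactification of $S'$. Logarithmic forms inject into cohomology \cite[3.2.13--14]{HodgeII}.
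\end{proof}

Now let $\Phi$ be an unramified transform, and let $M^\circ$ be as in Proposition \ref{transforms}. Put $M'=\MB(B,N)^{\irr}$, so that $\Phi(M^\circ)\subset M'$. By the lemma, the forms $\Omega_1,\ldots,\Omega_r$ of the factors of $M$ have independent classes in $H^2(M^\circ,\cc)$. By Proposition \ref{topology} these classes form a basis. Applying the lemma again gives an equality of forms
\begin{equation}\label{omega}
\Phi^*\Omega=\sum_{a=1}^rc_a\Omega_a\quad\text{on }M^\circ,\qquad c_a\in\cc .
\end{equation}

\subsection{The graph as a jump locus}

Let $M^\flat\subset M^\circ$ be a dense Zariski open subset on which the number $\beta(E(\sigma))$ of Lemma \ref{betti} has a constant value $\beta_0$. Consider
\[
\Sigma=\{(\sigma,\tau)\in M^{\irr}\times M':\ b(Y,E(\sigma)\otimes f^*\tau^\vee)>N\beta_0\}.
\]
By Lemma \ref{betti}, a point $(\sigma,\tau)$ with $\sigma\in M^\flat$ lies in $\Sigma$ exactly when $\tau|_U$ is one of the $\Phi_j(\sigma)$. These are pairwise distinct and continuous in $\sigma$. So the graph of $\Phi|_{M^\flat}$ is open in $\Sigma$, and it consists of smooth points. By Lemma \ref{jump}, on $M^\flat$ the differential $d\Phi$ commutes with $I$ and carries $\xi$ to $\xi$. It commutes with $J$ because $\Phi$ is algebraic.

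The imaginary part of \eqref{omega} reads
\[
\Phi^*\omega_I=\sum_a({\rm Re}\,c_a)\,\omega_{I,a}+\sum_a({\rm Im}\,c_a)\,\omega_{K,a}.
\]
The left side and the $\omega_{I,a}$ are invariant under $I$, whereas the $\omega_{K,a}$ change sign. Hence the $c_a$ are real and $\Phi^*\omega_I=\sum c_a\omega_{I,a}$. It follows that $\Phi^*\mathbf g=\sum c_a\mathbf g_a$. Therefore $c_a\geq0$, with equality exactly when $\Phi$ is independent of $\sigma_a$.

Finally, contract $\Phi^*\omega_I=\sum c_a\omega_{I,a}$ with $\xi$. By (H2), the function $\mu(\Phi(\sigma))-\sum c_a\mu(\sigma_a)$ has zero differential on the connected manifold $M^\flat$. This proves part 3 of Theorem \ref{mainth}.

\begin{corollary}\label{bounded}
If an unramified transform $\Phi$ is bounded on a subset $S\subset M$, then the projection of $S$ to $M_a$ is bounded for every $a\in A$.
\end{corollary}

\begin{proof}
We may enlarge $S$ to the preimage of a bounded open set. Then $S$ is open, so $S\cap M^\flat$ is dense in it. On $S\cap M^\flat$ apply the energy formula and (H3).
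\end{proof}

\section{Finiteness}\label{sec-fin}

A transform over a curve usually has local monodromies of infinite order, which no covering can remove. We show that middle convolution removes them, and deduce part 1 of Theorem \ref{mainth}. Call two transforms \emph{equivalent} if they are bounded on the same subsets of $M$.

\subsection{Elementary operations}

Let $U=\mathbb A^1-S$ with $S$ finite, and let $\lambda\neq1$ be a root of unity. We recall the following properties of the middle convolution $\MC_\lambda$ of local systems on $U$ \cite{Katz,DR1,DR2}.
\begin{enumerate}
\item[(M1)] $\MC_\lambda W$ is a quotient of $R^1{\rm pr}_{2!}({\rm pr}_1^*W\otimes\mathcal K_\lambda)$, where $\mathcal K_\lambda$ is the Kummer local system of $y-x$ on $U\times U-\Delta$.
\item[(M2)] $\MC_\lambda W$ is a quotient of a representation on $W_u^{\oplus S}$ in which the standard generators act by block matrices. Each block is a fixed linear combination of the identity and the monodromy matrices of $W$.
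\item[(M3)] If $W$ is irreducible of rank at least $2$, then $\MC_\lambda W$ is irreducible and $\MC_{\lambda^{-1}}\MC_\lambda W\cong W$.
\item[(M4)] Suppose in addition that $W$ has monodromy $-1$ at $\infty$, and that $\lambda^{\pm1}$ are not eigenvalues of any local monodromy. Then $\MC_\lambda W$ has semisimple monodromy at $\infty$. At a point of $S$, the Jordan blocks of $W$ with eigenvalue $1$ shrink by one, the other blocks keep their sizes, and all new blocks have size one.
\end{enumerate}

An \emph{elementary operation} on local systems over a curve is one of the following: pushforward by a finite \'etale map, pullback by a finite \'etale map, or (in rank at least $2$) a twist by a rank one local system of finite order followed by $\MC_\lambda$.

\begin{lemma}\label{operation}
Let $\Phi$ be a transform over a curve and let $\mathcal O$ be an elementary operation. There is a transform $\Phi'$, equivalent to $\Phi$, such that $\Phi'(\sigma)$ is a constituent of $\mathcal O(\Phi(\sigma))$ for a Zariski dense set of $\sigma$.
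\end{lemma}

\begin{proof}
A rank one local system of finite order is a summand of the direct image of the constant sheaf under a cyclic cover. Together with (M1), this shows that the constituents of $\mathcal O(W)$ occur in $T_{D_1}(W)$ for a diagram $D_1$ independent of $W$. By Lemma \ref{compose}, the constituents of $\mathcal O(\Phi(\sigma))$ occur in $T_{D_2}(\sigma)$ for a projective diagram $D_2$. This diagram has finitely many transforms. So one of them, $\Phi'$, gives a constituent of $\mathcal O(\Phi(\sigma))$ for all $\sigma$ in a Zariski dense set $Z\subset M^\circ$. By density, all values of $\Phi'$ extend to the curve on which $\mathcal O(\Phi(\sigma))$ is defined.

In each of the three cases $\mathcal O(W)$ is a quotient of a representation whose matrices depend regularly on those of $W$, compatibly with conjugation. For convolution this is (M2). Hence for each loop $\gamma$ there is a monic polynomial $P_\gamma$, whose coefficients are regular functions on $\MB(U,N)$, such that the characteristic polynomial of $\gamma$ on $\Phi'(\sigma)$ divides $P_\gamma(\Phi(\sigma))$ for $\sigma\in Z$. Divisibility of monic polynomials is a closed condition, so it holds on all of $M$. Therefore $\Phi'$ is bounded wherever $\Phi$ is.

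Conversely, for $\sigma\in Z$ the local system $\Phi(\sigma)$ is a constituent of the reverse operation applied to $\Phi'(\sigma)$. For coverings this is Frobenius reciprocity, and for convolution it is (M3). The same argument shows that $\Phi$ is bounded wherever $\Phi'$ is.
\end{proof}

\subsection{Reduction to the unramified case}

\begin{proposition}\label{unram}
Every transform is equivalent to an unramified one.
\end{proposition}

\begin{proof}
Restrict to a curve whose fundamental group surjects onto $\pi_1(U)$. Then shrink the curve and push forward to $\pp^1$, using Lemma \ref{operation}. We may thus assume that $U\subset\pp^1$.

By Lemma \ref{betti} the local eigenvalues of $\Phi(\sigma)$ lie in a fixed finite set of roots of unity. So the local Jordan forms are constant on a dense Zariski open subset of $M$. Let $\delta(\Phi)$ be the sum of $\ell-1$ over all their blocks, at all punctures, where $\ell$ is the size of the block.

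Suppose that $\delta(\Phi)>0$. Choose a puncture $s$ with a block of size at least $2$, and let $\alpha$ be its eigenvalue. Choose two points of $U$, call them $s'$ and $\infty$, and remove them. Twist by the rank one local system with monodromies $\alpha^{-1},-\alpha,-1$ at $s,s',\infty$. Then apply $\MC_\lambda$ with $\lambda$ as in (M4). By (M3), (M4) and Lemma \ref{operation} we obtain an equivalent transform $\Phi'$ with $\delta(\Phi')<\delta(\Phi)$.

After finitely many steps $\delta=0$, so the local monodromies at a general $\sigma$ have finite order dividing some fixed $m$. Pull back to a curve $B'\to\pp^1$ of genus at least $2$ whose ramification indices over the punctures are divisible by $m$. The resulting transform sends a Zariski dense subset of $M$ into the closed subvariety $\MB(B',N')$. Hence it is unramified.
\end{proof}

We can now prove part 1 of Theorem \ref{mainth}. A nonconstant regular function on $M_a$ is unbounded. So $a\in A$ exactly when $\Phi$ is unbounded on some slice of $M$ on which only $\sigma_a$ varies. Equivalent transforms therefore have the same set $A$. By Proposition \ref{unram} and Corollary \ref{bounded}, the map $\prod_{a\in A}M_a\to\MB(U,N)$ is proper. A proper morphism of affine varieties is finite.

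\section{Construction of the inverse}\label{sec-inv}

We first give a criterion for a local system on a curve to be obtained from a given local system $W$. We then verify it for $W=\Phi(\sigma)$ using finiteness, and finally make the resulting diagram independent of $\sigma$.

\subsection{The spectral action}

Fix a finite family of smooth projective curves $C_\nu$ and ranks $m_\nu\geq1$. Let $\LS$ be the product of the derived stacks of flat bundles of rank $m_\nu$ on $C_\nu$. It is quasi-smooth, and it carries universal flat bundles $\Ee_\nu\in\DMod(C_\nu)\otimes\QCoh(\LS)$. Let $\Bun$ be the corresponding product of stacks of vector bundles. The next theorem follows from the case of one factor by taking tensor products.

\begin{theorem}\label{spectral}
\begin{enumerate}
\item {\rm (Drinfeld--Gaitsgory \cite[Corollary 4.5.5]{Outline}, see also \cite{GR})} There is a monoidal action $\star$ of $\QCoh(\LS)$ on $\DMod(\Bun)$ under which $\Ee_\nu$ and $\Ee_\nu^\vee$ act by the two basic Hecke functors
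\[
\DMod(\Bun)\to\DMod(C_\nu\times\Bun).
\]
Up to shift, these are given by pullback and pushforward along the stack of length one modifications of the $\nu$-th bundle, in the two directions.
\item {\rm (\cite{FGV,Vanishing}; for this formulation see \cite{FR})} For every tuple $x\in\LS(\cc)$ of irreducible local systems there is a nonzero holonomic $\Aa\in\DMod(\Bun)$ with $\QQ\star\Aa\cong\QQ_x\otimes\Aa$ for all $\QQ\in\QCoh(\LS)$.
\end{enumerate}
\end{theorem}

Let $W$ be a local system on a smooth connected variety $U$, regarded as a connection with regular singularities. Let $Z$ be a smooth variety having, on each component, finite lists of morphisms $q_i$ to $U$ and $p_j$ to curves $C_{\nu(j)}$. Taking de Rham cohomology along $Z$ gives an object $\PP_Z\in\QCoh(\LS)$, whose fiber at $x'=(\sigma'_\nu)$ is
\[
(\PP_Z)_{x'}=R\Gamma\Big(Z,\ \bigotimes_iq_i^*W^\vee\otimes\bigotimes_jp_j^*\sigma'_{\nu(j)}\Big).
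\]
We call the $\PP_Z$ \emph{standard complexes}. They are perfect: after pushing forward to $\prod_jC_{\nu(j)}$, we are taking the de Rham cohomology of a family of flat bundles on a projective variety, with coefficients in a fixed holonomic complex. Disjoint unions and products of the varieties $Z$ show that sums and tensor products of standard complexes are standard.

\subsection{Isolated points of jump loci}

Write $b(\PP_x)$ for the total dimension of the cohomology of a fiber.

\begin{proposition}\label{isolated}
Let $\PP$ be a direct summand of a standard complex, and let $x=(\sigma_\nu)$ be a tuple of irreducible local systems. Suppose that $x$ is isolated among the tuples $x'$ of irreducible local systems with $b(\PP_{x'})\geq b(\PP_x)$. Then every $\sigma_\nu$ is obtained from $W$.
\end{proposition}

\begin{proof}
\emph{Step 1: a complex supported at $x$.}
Let $e$ and $o$ be the dimensions of the even and odd cohomology of $\PP_x$. Let $S$ be the Schur functor of the rectangle with $e$ rows and $o$ columns. It annihilates a super vector space of dimension $(e'|o')$ exactly when $e'<e$ and $o'<o$ \cite[1.9]{DeligneTens}. Near $x$ the Euler characteristic of the fibers of $\PP$ is constant. So near $x$ the support of $S(\PP)$ is the locus $b(\PP_{x'})\geq b(\PP_x)$.

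It follows that $x$ is open in this support. It is also a closed point of $\LS$, since the $\sigma_\nu$ are irreducible. Hence $S(\PP)$ has a direct summand $\QQ$ with support exactly $\{x\}$. As $S(\PP)$ is a summand of a tensor power of $\PP$, the complex $\QQ$ is a direct summand of some standard complex $\PP_Z$.

\smallskip
\emph{Step 2: the diagram.}
Fix $\nu$. For points $F,F'\in\Bun(\cc)$ let $i_F,i_{F'}$ be the corresponding maps from a point, and put $\delta_F=i_{F*}\cc$. Define
\[
\Theta:\QCoh(\LS)\to{\rm Vect},\qquad \Theta(\mathsf G)=i_{F'}^!(\mathsf G\star\delta_F),
\]
and consider the complexes of $D$-modules on $C_\nu$
\[
\mathcal N=({\rm id}\otimes\Theta)(\Ee_\nu^\vee\otimes\QQ),\qquad
\mathcal N_Z=({\rm id}\otimes\Theta)(\Ee_\nu^\vee\otimes\PP_Z).
\]
The first is a direct summand of the second.

Let $Z_F$ parametrize a point $z\in Z$, a point $c\in C_\nu$, and a chain of length one modifications of $F$, in the appropriate directions, at $p_1(z),\ldots,p_k(z),c$. It is a tower of projective bundles over $Z\times C_\nu$. By Theorem \ref{spectral}, base change and the projection formula, $(\Ee_\nu^\vee\otimes\PP_Z)\star\delta_F$ is the direct image of $\bigotimes q_i^*W^\vee$ under $Z_F\to C_\nu\times\Bun$, up to a shift on each component. In particular it is regular holonomic.

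Let $Y'$ be the reduced fiber product of $Z_F\to\Bun$ with $i_{F'}$. It is affine and of finite type over $Z_F$, so it is a variety. The maps $f':Y'\to C_\nu$ and $q_i:Y'\to U$ form a diagram $D'$. By base change again, the Verdier dual of $\mathcal N_Z$ corresponds to $Rf'_!(\bigotimes q_i^*W)$, up to a shift on each component. So it suffices to choose $F,F'$ such that $\sigma_\nu^\vee$ is a constituent of a cohomology module of $\mathcal N$. Then $\sigma_\nu$ is a constituent of $T_{D'}(W)$.

\smallskip
\emph{Step 3: the constituents of $\mathcal N$.}
Since $\LS$ is quasi-smooth, the perfect complex $\QQ$ is bounded with coherent cohomology. It is supported at $x$. Hence it is a finite iterated extension of shifts of objects $\iota_*\kappa$, where $\iota:B{\rm Aut}(x)\to\LS$ is the residual gerbe and $\kappa$ is a character of the torus ${\rm Aut}(x)$. For another character $\kappa'$ we have
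\[
\Ee_\nu^\vee\otimes\iota_*\kappa\cong\sigma_\nu^\vee\boxtimes\iota_*\kappa' .
\]
So $\mathcal N$ is a finite iterated extension of direct sums of shifts of $\sigma_\nu^\vee$. Since $\sigma_\nu^\vee$ is simple, it is the only possible constituent of the cohomology of the holonomic complex $\mathcal N$.

\smallskip
\emph{Step 4: nonvanishing.}
Fix $c\in C_\nu$ and put $\QQ'=\Ee_\nu^\vee|_c\otimes\QQ$. This is a perfect complex with $\QQ'_x\neq0$. Take $\Aa$ as in Theorem \ref{spectral}, and choose $F$ with $i_F^*\Aa\neq0$. The actions of $\QQ'$ and of its dual are adjoint, so
\[
R\!\Hom(\Aa,\QQ'\star\delta_F)\cong R\!\Hom(\QQ'^{\vee}\star\Aa,\delta_F)\cong\QQ'_x\otimes(i_F^*\Aa)^\vee\neq0 .
\]
Thus $\QQ'\star\delta_F$ is nonzero. It is holonomic by Step 2, so it has a nonzero $!$-fiber at some point $F'$. Up to shift, this fiber is the $!$-fiber of $\mathcal N$ at $c$. Hence $\mathcal N\neq0$, and Step 3 finishes the proof.
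\end{proof}

\subsection{The jump conditions for a transform}

\begin{proposition}\label{pointwise}
Let $\Phi$ be a transform, $\sigma\in M$ and $a\in A$. Then $\sigma_a$ is obtained from $W=\Phi(\sigma)$.
\end{proposition}

\begin{proof}
We may assume that $U$ is an affine curve. We may also assume that $\sigma_b$ is trivial for $b\notin A$, since this does not change $W$. Write $T$ for the direct image from which $\Phi$ comes.

Let $x=(\sigma_\nu)$ list the irreducible summands of all the $\sigma_b$ with $b\in A$, with multiplicity. For a tuple $x'=(\sigma'_\nu)$ of the same ranks, form the corresponding direct sums $\sigma'_b$, and keep $\sigma'_b$ trivial for $b\notin A$. Let $W_l$ be the distinct irreducible summands of $W$. Let $\PP$ be the direct sum of the complexes on $\LS$ with fibers
\[
R\Gamma(C_b,\det\sigma'_b)\ \ (b\in A),\qquad R\Gamma(Y_u,E(\sigma')),\qquad R\Gamma(f^{-1}(U),f^*W_l^\vee\otimes E(\sigma')).
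\]
Each is a direct summand of a standard complex, hence so is $\PP$. We verify the hypothesis of Proposition \ref{isolated}.

Suppose that $x^{(m)}\to x$ is a sequence with $b(\PP_{x^{(m)}})\geq b(\PP_x)$, and let $\sigma^{(m)}$ be the corresponding tuples. By semicontinuity, for large $m$ each of the displayed complexes has the same Betti numbers at $x^{(m)}$ as at $x$. The first ones show that the determinants are trivial, so $\sigma^{(m)}\in M$. The second shows that $\rk T(\sigma^{(m)})=\rk T(\sigma)$. It also shows that the character of $T(\sigma^{(m)})$ converges to that of $T(\sigma)$, because direct images form an algebraic family where the Betti numbers of the fiber are constant.

The Leray spectral sequence over the affine curve $U$ degenerates, so the total Betti number of the third complex is
\[
2\dim\Hom(W_l,T(\sigma'))-\chi(U)\,\rk W_l\,\rk T(\sigma').
\]
Hence $W_l$ has the same multiplicity in $T(\sigma^{(m)})$ as in $T(\sigma)$. We can therefore write
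\[
T(\sigma^{(m)})=W^\sharp\oplus T_m,\qquad T(\sigma)=W^\sharp\oplus T_\infty .
\]
Here $W^\sharp$ is a sum of copies of the $W_l$, no $W_l$ occurs in $T_\infty$, and $T_m\to T_\infty$ in the character variety.

By Proposition \ref{transforms}, $\Phi(\sigma^{(m)})=G_m\oplus H_m$ with $G_m$ a summand of $W^\sharp$ and $H_m$ a summand of $T_m$. Pass to a subsequence on which $G_m$ is constant. Since $\Phi(\sigma^{(m)})\to W$, the characters of $H_m$ converge, and so do those of their complements in $T_m$. A limit of characters of a given rank is a character. So the limit of the $H_m$ is a common summand of $W$ and $T_\infty$, and it must be zero. Thus $\Phi(\sigma^{(m)})=W$ along the subsequence.

By part 1 of Theorem \ref{mainth} this leaves finitely many possibilities for $\sigma^{(m)}$, hence for $x^{(m)}$. So $x^{(m)}=x$ for large $m$ in the subsequence. This proves that $x$ is isolated.
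\end{proof}

\subsection{Completion of proofs}

It remains to find one diagram which works for all $\sigma$. Fix $a\in A$. Let $k\subset\cc$ be a countable algebraically closed field over which the morphism $\Phi$ is defined. For a diagram $D'$ from $U$ to $C_a$, let $S(D')\subset M$ be the set of $\sigma$ such that every summand of $\sigma_a$ occurs in $T_{D'}(\Phi(\sigma))$.

The construction $T_{D'}$ is topological, so it makes sense with coefficients in any $k$-algebra. By generic freeness, the representation variety of $\pi_1(U)$ has a finite stratification over $k$ such that $T_{D'}$ is an algebraic family of representations on each stratum. By Chevalley's theorem, $S(D')$ is then constructible and defined over $k$.

By Proposition \ref{pointwise} the sets $S(D')$ cover $M(\cc)$. Every point of the scheme $M_k$ is the image of a complex point, so they cover $M_k$. The constructible topology is quasi-compact, so finitely many of them suffice. The disjoint union of the corresponding diagrams is the required $D_a$. This proves part 2 and completes the proof of Theorem \ref{mainth}.

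\section{Further considerations}\label{further}

We prove the two corollaries, and then say where the hypotheses were used.

\subsection{Proofs of the corollaries}

Replacing the $\sigma_b$ with $b\notin A$ by trivial local systems does not change $\Phi(\sigma)$. So by Proposition \ref{transforms}, $\Phi(\sigma)$ is obtained from $(\sigma_a)_{a\in A}$. Conversely, by Theorem \ref{mainth}, each of these $\sigma_a$ is obtained from $\Phi(\sigma)$.

\begin{proof}[Proof of Corollary \ref{reflect}]
It suffices to check that both properties pass from a semisimple tuple $L$ to any semisimple local system obtained from it. For geometric origin this is the argument of Lemma \ref{compose}(2), with no curves, applied to each member of $L$. If the members of $L$ are integral, they preserve lattices over the ring of integers of a number field \cite{Bass}. Then so does $T_D(L)$, and its eigenvalues are algebraic integers.
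\end{proof}

\begin{proof}[Proof of Corollary \ref{minimal}]
By Lemma \ref{compose}, $V$ is a constituent of $T_D(\sigma)$ for a projective diagram $D$. The open set $M^\circ$ of $D$ is defined over $\qq$, so it contains $\sigma$. Hence $V=\Phi(\sigma)$ on a dense open set, for some transform $\Phi$. The set $A$ of $\Phi$ has the required properties.

If $A'$ has them too and $b\in A'$, then $\sigma_b$ is obtained from $(\sigma_a)_{a\in A}$ by Lemma \ref{compose}. Its traces are then algebraic over the field generated by the traces of these $\sigma_a$. Since $\sigma$ is very general and $\dim M_b>0$, this forces $b\in A$. By symmetry $A=A'$.
\end{proof}

\subsection{The hypotheses}

The determinant has to be fixed: on the $GL_n$ character variety, $\sigma\mapsto\det\sigma$ is neither constant nor finite. The restriction $(g_a,n_a)\neq(2,2)$ enters only through Proposition \ref{topology}.

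The output variety $U$ and the ramification of $\Phi(\sigma)$ are arbitrary, but we have treated only unramified inputs on curves. For an input on a variety of higher dimension, the argument would need a replacement for Theorem \ref{spectral}, and we do not know one.

Finally, the inverse is built from explicit spaces of chains of modifications, but the bundles $F$ and $F'$ at the ends of the chains come from an existence argument. We have no effective way to choose them.

\begin{thebibliography}{99}
\small

\bibitem{Arapura} D. Arapura, \emph{Geometry of cohomology support loci II: integrability of Hitchin's map}, arXiv:alg-geom/9701014.

\bibitem{Bass} H. Bass, \emph{Groups of integral representation type}, Pacific J. Math. 86 (1980).

\bibitem{BHJL} I. Biswas, J. Hurtubise, L. Jeffrey, S. Lawton, \emph{Induced representations on character varieties of surfaces}, arXiv:2511.07817.

\bibitem{Brylinski} J.-L. Brylinski, \emph{Transformations canoniques, dualit\'e projective, th\'eorie de Lefschetz, transformations de Fourier et sommes trigonom\'etriques}, Ast\'erisque 140--141 (1986).

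\bibitem{DU} G. Daskalopoulos, K. Uhlenbeck, \emph{An application of transversality to the topology of the moduli space of stable bundles}, Topology 34 (1995).

\bibitem{HodgeII} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

\bibitem{DeligneTens} P. Deligne, \emph{Cat\'egories tensorielles}, Moscow Math. J. 2 (2002).

\bibitem{DR1} M. Dettweiler, S. Reiter, \emph{An algorithm of Katz and its application to the inverse Galois problem}, J. Symbolic Comput. 30 (2000).

\bibitem{DR2} M. Dettweiler, S. Reiter, \emph{Middle convolution of Fuchsian systems and the construction of rigid differential systems}, J. Algebra 318 (2007).

\bibitem{DPS} R. Donagi, T. Pantev, C. Simpson, \emph{Direct images in non abelian Hodge theory}, arXiv preprint (2016).

\bibitem{DPS2} R. Donagi, T. Pantev, C. Simpson, \emph{Twistor Hecke eigensheaves in genus 2}, arXiv:2403.17045.

\bibitem{Faergeman} J. F\ae rgeman, \emph{Motivic realization of rigid $G$-local systems on curves and tamely ramified geometric Langlands}, arXiv:2405.18268.

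\bibitem{FR} J. F\ae rgeman, S. Raskin, \emph{Non-vanishing of geometric Whittaker coefficients for reductive groups}, arXiv:2207.02955.

\bibitem{Faltings} G. Faltings, \emph{Stable $G$-bundles and projective connections}, J. Algebraic Geom. 2 (1993).

\bibitem{FG} V. Fock, A. Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES 103 (2006).

\bibitem{FGV} E. Frenkel, D. Gaitsgory, K. Vilonen, \emph{On the geometric Langlands conjecture}, J. Amer. Math. Soc. 15 (2002).

\bibitem{Fujiki} A. Fujiki, \emph{Hyperk\"ahler structure on the moduli space of flat bundles}, in Lecture Notes in Math. 1468 (1991).

\bibitem{Vanishing} D. Gaitsgory, \emph{On a vanishing conjecture appearing in the geometric Langlands correspondence}, Ann. of Math. 160 (2004).

\bibitem{Outline} D. Gaitsgory, \emph{Outline of the proof of the geometric Langlands conjecture for $GL_2$}, Ast\'erisque 370 (2015).

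\bibitem{GR} D. Gaitsgory, S. Raskin, \emph{Proof of the geometric Langlands conjecture I: construction of the functor}, arXiv:2405.03599.

\bibitem{Goldman} W. Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. 54 (1984).

\bibitem{GM} M. Goresky, R. MacPherson, \emph{Stratified Morse theory}, Springer (1988).

\bibitem{Hitchin} N. Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. 55 (1987).

\bibitem{Katz} N. Katz, \emph{Rigid local systems}, Ann. of Math. Studies 139 (1996).

\bibitem{KW} T. Kr\"amer, R. Weissauer, \emph{Vanishing theorems for constructible sheaves on abelian varieties}, J. Algebraic Geom. 24 (2015).

\bibitem{Milnor} J. Milnor, \emph{Introduction to algebraic $K$-theory}, Ann. of Math. Studies 72 (1971).

\bibitem{RBC} A. Rapinchuk, V. Benyash-Krivetz, V. Chernousov, \emph{Representation varieties of the fundamental groups of compact orientable surfaces}, Israel J. Math. 93 (1996).

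\bibitem{Sabbah} C. Sabbah, \emph{Polarizable twistor $\mathcal D$-modules}, Ast\'erisque 300 (2005).

\bibitem{SimpsonHBLS} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).

\bibitem{SimpsonFam} C. Simpson, \emph{Some families of local systems over smooth projective varieties}, Ann. of Math. 138 (1993).

\bibitem{SimpsonSub} C. Simpson, \emph{Subspaces of moduli spaces of rank one local systems}, Ann. Sci. \'ENS 26 (1993).

\bibitem{SimpsonMod} C. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety II}, Publ. Math. IH\'ES 80 (1994).

\bibitem{Szabo} S. Szab\'o, \emph{The Plancherel theorem for Fourier--Laplace--Nahm transform for connections on the projective line}, Comm. Math. Phys. 338 (2015).

\bibitem{Verdier} J.-L. Verdier, \emph{Stratifications de Whitney et th\'eor\`eme de Bertini--Sard}, Invent. Math. 36 (1976).

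\end{thebibliography}

\end{document}
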